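\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[The Bergman function of a K\"ahler class]{Asymptotic expansion of the Bergman function of an arbitrary K\"ahler class}
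\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tian--Catlin--Zelditch expansion on every compact K\"ahler manifold, with no line bundle. In the extremal problem defining the Bergman function we replace holomorphic sections by all $\omega$-plurisubharmonic functions, and the tensor power by a real parameter. We show that this nonlinear problem has a complete asymptotic expansion with the classical coefficients, and that the remainder is exponentially small for real analytic metrics. We deduce an asymptotic Riemann--Roch formula for transcendental classes, the expansion of the $L^p$ Bergman kernels for all $p>0$, and an approximation of Yau's metrics by balanced metrics on manifolds which need not be projective.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,\omega)$ be a compact connected K\"ahler manifold with a smooth positive volume form $\mu$, and put $dd^c=\frac{\sqrt{-1}}{2\pi}\del\dbar$. When $\omega$ is the curvature form of a Hermitian holomorphic line bundle $L$, the \emph{Bergman function} of $L^{\otimes k}$ is the value on the diagonal of the Bergman kernel $K_k$. It is given by
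\begin{equation}\label{classical}
K_k(x,x)=\sup_{0\ne\sigma\in H^0(M,L^{\otimes k})}\frac{|\sigma(x)|^2}{\int_M|\sigma|^2\,d\mu}.
\end{equation}
Such an $L$ exists only if $M$ is projective and $[\omega]$ is integral.

For a smooth closed real $(1,1)$-form $\theta$, let $\PSH(M,\theta)$ be the set of quasi-plurisubharmonic functions $u\not\equiv-\infty$ with $\theta+dd^cu\ge0$. Each section in \eqref{classical} satisfies $|\sigma|^2=e^{ku}$ for some $u\in\PSH(M,\omega)$. For a real number $s>0$ we therefore define the \emph{Bergman function of $\theta$} by
\begin{equation}\label{def}
\cB_s(\theta,\mu)(x):=\sup_{u\in\PSH(M,\theta)}\frac{e^{su(x)}}{\int_Me^{su}\,d\mu},
\end{equation}
with value $0$ if there is no such $u$. We abbreviate $\cB_s=\cB_s(\omega,\mu)$. By compactness the supremum defining $\cB_s(x)$ is attained, and we call a maximizer an \emph{extremal} at $x$.

The competitors in \eqref{def} do not come from a Hilbert space, and there are far more of them than in \eqref{classical}. Our main result is that this changes no term of the expansion.

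\begin{thm}\label{main}
For every $N$ there is a constant $C_N$ such that, for all large real $s$,
\begin{equation}\label{expansion}
\sup_M\Big|\cB_s-\sum_{j=0}^Na_js^{n-j}\Big|\le C_Ns^{n-N-1}.
\end{equation}
The $a_j$ are the same local expressions in $\omega$ and $\mu$ that occur in the expansion of \eqref{classical}. In particular, $a_0=1$ and $a_1=\frac12\Scal$ when $\mu=\omega^n/n!$.

If $\omega$ and $\mu$ are real analytic, there are constants $c_0,c,C>0$ such that, for all large $s$,
\begin{equation}\label{analytic}
\sup_M\Big|\cB_s-\sum_{j<\lfloor c_0s\rfloor}a_js^{n-j}\Big|\le Ce^{-cs}.
\end{equation}
\end{thm}

The integral of \eqref{classical} is $\dim H^0(M,L^{\otimes k})$. The integral of $\cB_s$ is a substitute for this dimension, to all orders.

\begin{cor}[Riemann--Roch for a K\"ahler class]\label{RR}
For $\mu=\omega^n/n!$,
\[
\int_M\cB_s\,d\mu=\int_Me^{s[\omega]}\,\Td(M)+O(s^{-\infty}).
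\]
The error is $O(e^{-cs})$ if $\omega$ is real analytic.
\end{cor}

The extremals themselves are perturbations of the Bargmann--Fock Gaussian.

\begin{thm}[Near-diagonal expansion]\label{near}
Let $u$ be any extremal at $x$, normalized by $\int_Me^{su}d\mu=1$. In an adapted chart at $x$ (see \S\ref{notation}) put $z=v/\sqrt s$ and write $e^{su}d\mu=F_s(v)\,dV(v)$. Then for every $N$,
\[
\int\Big|F_s(v)-e^{-|v|^2}\Big(1+\sum_{j=1}^N\frac{c_j(v,\bar v)}{s^{j/2}}\Big)\Big|\,dV(v)\le C_Ns^{-(N+1)/2},
\]
the integral being over the rescaled chart. The $c_j$ are the polynomials which occur in the expansion of $|K_k(\cdot,x)|^2d\mu/K_k(x,x)$ in the polarized case.
\end{thm}

For line bundles, the leading term of \eqref{classical} is due to Tian \cite{Ti} and the full expansion to Catlin \cite{Ca} and Zelditch \cite{Ze}. The coefficients were studied by Lu \cite{Lu}. Direct proofs were found by Berman, Berndtsson and Sj\"ostrand \cite{BBS} and by Hezari, Kelleher, Seto and Xu \cite{HKSX}, whose paper is our starting point. The exponentially small remainder for analytic metrics was obtained by Rouby, Sj\"ostrand and V\~u Ng\d{o}c \cite{RSV} and by Deleporte \cite{De}; see also \cite{Ch,HX,DHS}. All of these results concern a linear projection.

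The envelope \eqref{def} is a form of Tsuji's supercanonical metric \cite{Ts}, which extends a construction of Narasimhan and Simha \cite{NS}. Its regularity was studied by Berman and Demailly \cite[\S5]{BD}, and Lazi\'c \cite{La} considered it in arbitrary pseudoeffective classes. We know of no earlier asymptotic expansion for it. A different transcendental substitute for the Bergman kernel, defined by a Monge--Amp\`ere equation, was proposed by Berman \cite{Be2}.

\begin{rmk}
The exponential order in \eqref{analytic} is optimal. On a torus $\bC^n/\Gamma$ with $\omega=dd^c|z|^2$ and $\mu=\omega^n/n!$, all $a_j$ with $j\ge1$ vanish. The competitor $u=-\min_{\gamma\in\Gamma}|z-\gamma|^2$ gives $\cB_s(0)\ge s^n+e^{-Cs}$. Our estimates for $\cB_s$ are in the uniform norm; we make no claim about its derivatives.
\end{rmk}

\subsection{Sketch of proof}
In \S\ref{local} we construct a local reproducing kernel. Its normalized squared modulus is a probability measure $\nu_s$ whose mean value on a pluriharmonic function is, up to a negligible error, the value at the center. The new ingredient is Proposition \ref{jensen}: up to a negligible error, $\nu_s$ satisfies the sub-mean value inequality for \emph{every} plurisubharmonic function. The reproducing property alone does not imply this. In \S\ref{proofjensen} we write $\nu_s-\nu_{s+1}$ as $dd^c$ of a positive $(n-1,n-1)$-form plus a small remainder, and then sum over $s,s+1,\dots$.

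Convexity of the exponential now gives the sharp upper bound (\S\ref{remainder}). The lower bound comes from gluing the local extremal to a constant (\S\ref{global}), so no $\dbar$-estimate is needed for \eqref{expansion} and \eqref{analytic}. The coefficients are identified in \S\ref{coefficients}.

\subsection{Line bundles, arbitrary classes and balanced metrics}
Suppose first that $\omega$ is the curvature of $L$. For $p>0$ the \emph{$L^p$ Bergman function} is
\[
\cB_{k,p}(x):=\sup_{0\ne\sigma\in H^0(M,L^{\otimes k})}\frac{|\sigma(x)|^p}{\int_M|\sigma|^p\,d\mu};
\]
see Chen and Zhang \cite{CZ} for the theory on domains. The next result includes the nonconvex range $p<1$.

\begin{thm}\label{Lp}
Fix $p_0<\infty$. Uniformly on $M$ and for $0<p\le p_0$,
\[
\cB_{k,p}\sim\sum_{j\ge0}a_j\,(kp/2)^{n-j}\qquad\text{as }kp\to\infty.
\]
If $\omega$ and $\mu$ are real analytic, then $0\le\cB_{kp/2}-\cB_{k,p}\le Ce^{-ckp}$ for $kp$ large.
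\end{thm}

Next let $\theta$ be any smooth closed real $(1,1)$-form. Put
\[
V=\sup\{u\in\PSH(M,\theta):u\le0\},\qquad \cC=\{V=0\}.
\]
The following is a transcendental counterpart of results of Berman \cite{Be1} on line bundles.

\begin{thm}\label{big}
The function $\cB_s(\theta,\mu)$ has the expansion $\sum_ja_j(\theta,\mu)s^{n-j}$ at almost every point of $\cC\cap\{\theta>0\}$, and locally uniformly in the interior of this set. Moreover $s^{-n}\cB_s(\theta,\mu)\,\mu\to\mathbf 1_{\cC}\,\theta^n/n!$ in total variation, and
\[
\vol([\theta])=\lim_{s\to\infty}\frac{n!}{s^n}\int_M\cB_s(\theta,\mu)\,d\mu.
\]
\end{thm}

Finally, assume $\mu(M)=\int_M\omega^n/n!$. For $\phi\in C(M)$ set
\begin{equation}\label{T}
\cT_s\phi(x):=\sup_{u\in\PSH(M,\omega)}\Big(u(x)-\frac1s\log\int_Me^{s(u-\phi)}d\mu\Big).
\end{equation}
For smooth $\phi$ we have $e^{s(\cT_s\phi-\phi)}=\cB_s(\omega+dd^c\phi,\mu)$. We call $\phi$ \emph{balanced} at level $s$ if $\cT_s\phi-\phi$ is constant. Donaldson \cite{Do} introduced the corresponding notion for sections of $L^{\otimes k}$ in order to approximate Calabi--Yau metrics on projective manifolds; for convergence in that setting see \cite{Ke,BBGZ}.

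\begin{thm}\label{balanced}
For all large $s$ there is a balanced $\phi_s\in C(M)\cap\PSH(M,\omega)$. There are smooth functions $f_0,f_1,\dots$, with $(\omega+dd^cf_0)^n/n!=\mu$, such that every balanced $\phi_s$ with $\int_M\phi_s\,d\mu=0$ satisfies, for all $N$,
\[
\sup_M\Big|\phi_s-\sum_{j=0}^Nf_js^{-j}\Big|=O(s^{-N-1}).
\]
\end{thm}

This applies, for instance, to every Ricci-flat K\"ahler metric on a non-projective K3 surface.

\subsection{Notations and conventions}\label{notation}
We write psh for plurisubharmonic, and $\Ball(\rho)$ for the ball of radius $\rho$ about $0\in\bC^n$. We put $z\cdot w=\sum z_jw_j$ and $dV=(dd^c|z|^2)^n/n!$, so that $\int e^{-|v|^2}dV=1$. Fix a smooth function $0\le\chi_0\le1$ with compact support in $\Ball(1)$ and equal to $1$ on $\Ball(1/2)$.

An \emph{adapted chart} at $x$ is a chart centered at $x$, obtained from a fixed finite atlas by an affine change, in which $\omega=dd^c|z|^2$ at $x$. These charts are taken of uniform size.

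A holomorphic function of $(z,w)\in\bC^{2n}$ which appears under an integral is evaluated at $w=\bar z$. Then $\del_{w_j}$ becomes $\del/\del\bar z_j$. We write $\|\cdot\|_\tau$ for the supremum over the polydisc of radius $\tau$. Positive constants $c,C$ may change from line to line, and $s$ is always large.

\section{Local construction}\label{local}

Fix $\Lambda\ge1$. Let $D(z,w)$ and $\Omega(z,w)$ be holomorphic and bounded by $\Lambda$ on the polydisc of radius $1/\Lambda$, and real for $w=\bar z$. Assume that
\begin{equation}\label{data}
D(z,0)=D(0,w)=0,\qquad D=z\cdot w+O(|(z,w)|^3),\qquad \Omega(0)\ge1/\Lambda.
\end{equation}
In \S\S\ref{local}, \ref{remainder} and \ref{proofjensen} all constants depend only on $n$ and $\Lambda$.

\subsection{Division}
By \eqref{data}, the gradients of $D$ have the form $D_w=Gz$ and $D_z=G'w$, where $G,G'$ are holomorphic matrices equal to the identity at the origin. Choose $r>0$ so small that $G^{-1}$, $(G')^{-1}$ and $1/\Omega$ are bounded on the polydisc of radius $3r$. For holomorphic $q(z,w)$ put
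\[
Pq=\frac{q(0,w)}{\Omega(0,w)},\qquad \Pi q=q(z,0)+q(0,w)-q(0,0).
\]

\begin{lemma}[Division]\label{division}
There are linear operators $X_j$ and $A_{ij}$, with norms at most $C$ for $\|\cdot\|_\tau$ whenever $r\le\tau\le2r$, such that
\begin{equation}\label{div}
q=\Omega\,Pq+\sum_jX_j(q)D_{w_j},\qquad q=\Pi q+\sum_{i,j}A_{ij}(q)D_{z_i}D_{w_j}.
\end{equation}
Moreover $A_{ij}(q)(0)=\del_{w_i}\del_{z_j}q(0)$.
\end{lemma}

\begin{proof}
We have $q-q(0,w)=\sum_jz_j\,\delta_jq$, where
\[
\delta_jq=z_j^{-1}\big[q(0,\dots,0,z_j,\dots,z_n,w)-q(0,\dots,0,z_{j+1},\dots,z_n,w)\big].
\]
The maximum principle gives $\|\delta_jq\|_\tau\le2\|q\|_\tau/\tau$. Apply this to $q-\Omega Pq$ and substitute $z=G^{-1}D_w$ to get the first identity.

The function $q-\Pi q$ vanishes for $z=0$ and for $w=0$. Hence each $\delta_j(q-\Pi q)$ vanishes for $w=0$ and can be divided in the same way by the $w_i$. Substituting also $w=(G')^{-1}D_z$ gives the second identity. Its quadratic terms give the value at the origin.
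\end{proof}

\subsection{Existence of coefficients}
Following \cite{BBS}, write $D=z\cdot\xi$ with $\xi=\int_0^1D_z(tz,w)\,dt$, and put $J=\det(\del\xi/\del w)$. Define
\begin{equation}\label{coeff}
Eq:=\sum_j\del_{w_j}X_j(q),\qquad a_j:=\frac{(E^jJ)(0)}{\Omega(0)}.
\end{equation}
The next proposition and Lemma \ref{reproducing} are a version of the known analytic parametrix \cite{RSV,De,Ch,HX,DHS}. We include short proofs because we need uniformity in $(D,\Omega)$.

\begin{prop}[Existence of the amplitude]\label{amplitude}
There is $c_0>0$ with the following property. Let $m=\lfloor c_0s\rfloor$ and $\beta_s(w)=\sum_{j<m}s^{-j}PE^jJ$. Then $\|\beta_s-PJ\|_{3r/2}\le C/s$ and
\begin{equation}\label{exact}
(J-\Omega\beta_s)e^{-sD}=\sum_j\del_{w_j}(b_je^{-sD})+e_s\,e^{-sD},
\end{equation}
where $\|b_j\|_{3r/2}\le C$ and $\|e_s\|_{3r/2}\le Ce^{-cs}$.
\end{prop}

\begin{proof}
By the first identity in \eqref{div},
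\[
(q-\Omega Pq)e^{-sD}=-s^{-1}\sum_j\del_{w_j}\big(X_j(q)e^{-sD}\big)+s^{-1}(Eq)e^{-sD}.
\]
Summing this over $q=s^{-j}E^jJ$, $j<m$, gives \eqref{exact} with $e_s=s^{-m}E^mJ$.

Cauchy's inequality gives $\|Eq\|_{\tau-\delta}\le C\|q\|_\tau/\delta$. Using it $j$ times with $\delta=r/2j$, we get $\|E^jJ\|_{3r/2}\le C(C_0j)^j$. Take $c_0=1/(eC_0)$. Then $(C_0j/s)^j\le(C_0j/s)e^{1-j}$ for $1\le j\le m$, which gives all the stated bounds.
\end{proof}

Since $PJ(0)=1/\Omega(0)\neq0$, we may set
\[
\alpha_s(z)=\overline{\beta_s(\bar z)/\beta_s(0)},\qquad Q_s(z,w)=\Omega(z,w)\,\alpha_s(z)\,\beta_s(w)/\beta_s(0).
\]
Then $\alpha_s$ is holomorphic, $\alpha_s(0)=1$, and $Q_s=\Omega|\alpha_s|^2$ for $w=\bar z$. Moreover
\begin{equation}\label{Qlimit}
\|Q_s-Q_\infty\|_{3r/2}\le C/s
\end{equation}
for a bounded holomorphic function $Q_\infty$ with $Q_\infty(0)=\Omega(0)$.

\section{Remainder estimates}\label{remainder}

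\subsection{The choice of the radius}
Fix a small $\rho_0<r/3$ such that $\frac12|z|^2\le D\le2|z|^2$ and $\frac12\le|\alpha_s|\le2$ on $\Ball(3\rho_0)$. It will be decreased once more in \S\ref{proofjensen}. We allow any radius
\[
s^{-1/4}\le\rho\le\rho_0 .
\]
The smallest radius will be used for smooth metrics and the largest for analytic ones.

Put $\chi(z)=\chi_0(z/\rho)$. For $t\ge s$, we write $\eta_t$ for any quantity of the form $Ce^{-ct\rho^2}$. Since $t\rho^2\ge t^{1/2}$, powers of $t$ and of $1/\rho$ are absorbed in $\eta_t$. For the same reason $\sum_{j\ge0}\eta_{s+j}$ and $\int_s^\infty\eta_t\,dt$ are $O(\eta_s)$. Note that $e^{-tD}\le e^{-t\rho^2/8}$ on the support of $d\chi$. With $\chi$ fixed, define for $t\geq s$
\[
Z_t=\int\chi\,Q_te^{-tD}dV,\qquad d\nu_t=Z_t^{-1}\chi\,Q_te^{-tD}dV.
\]
Thus $\nu_t$ is a probability measure.

\subsection{The local extremal problem}

\begin{prop}[Local extremal property]\label{extremal}
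Let $\Psi$ be psh on $\Ball(3\rho)$ with $\Psi(0)=0$. Let $I$ be the mass of the measure $\lambda=Z_s^{-1}e^{\Psi-sD}\Omega\,dV$ on $\Ball(3\rho)$. Then $I\ge1-\eta_s$. If $I\le2$, then in total variation
\[
\|\lambda-\nu_s\|\le C(I-1+\eta_s)^{1/2}.
\]
\end{prop}

We need two statements about $\nu_t$.

\begin{lemma}[Mean value property]\label{reproducing}
We have $Z_t^{-1}=t^n\beta_t(0)+O(\eta_t)$. For every bounded holomorphic function $f(z)$ on the polydisc of radius $r$,
\[
\int f\,d\nu_t=f(0)+O(\eta_t)\|f\|_r.
\]
\end{lemma}

\begin{prop}[Sub-mean value property]\label{jensen}
For every $\psi\not\equiv-\infty$ which is psh on $\Ball(2\rho)$,
\[
\psi(0)\le\int\psi\,d\nu_s+\eta_s\|\psi\|_{L^2(\Ball(\rho))}.
\]
\end{prop}

Proposition \ref{jensen} is the main step of the paper. It is proved in \S\ref{proofjensen}.

\begin{proof}[Proof of Proposition \ref{extremal}]
We may assume $I\le2$. The function $\psi=\Psi-\log|\alpha_s|^2$ is psh and $\psi(0)=0$. From $I\le 2$ we get $\int_{\Ball(3\rho)}e^\psi dV\le e^{Cs}$. The sub-mean value inequality on balls then gives $\psi\le Cs$ on $\Ball(2\rho)$.

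By \cite[4.4.5]{Ho}, the integrals $\int_{\Ball(1/2)}e^{-h}dV$ are uniformly bounded over psh functions $h<1$ on $\Ball(1)$ with $h(0)=0$. After rescaling, this gives $\|\psi\|_{L^2(\Ball(\rho))}\le Cs$. Proposition \ref{jensen} now yields $\int\psi\,d\nu_s\ge-\eta_s$. Since $\chi\lambda=e^\psi\nu_s$, we obtain
\[
\int(e^\psi-1-\psi)\,d\nu_s+\int(1-\chi)\,d\lambda\le I-1+\eta_s.
\]
Both integrals are nonnegative, which proves the first assertion. For the second, use the elementary bound $|e^\psi-1|\le C(h+\sqrt h)$, where $h=e^\psi-1-\psi$, and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reproducing}]
Let $(C_{jk})$ be the cofactor matrix of $(\del\xi_j/\del w_k)$. Then $\sum_k\del_{w_k}C_{jk}=0$ and $\sum_kC_{jk}\del_{w_k}\xi_l=J\delta_{jl}$. Therefore
\begin{equation}\label{piola}
z_jJe^{-tD}=-t^{-1}\sum_k\del_{w_k}(C_{jk}e^{-tD}).
\end{equation}
Put $Y(t)=\int\chi Je^{-tD}dV$. Writing $f-f(0)=\sum z_j\delta_jf$ and integrating by parts, we find
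\[
\int\chi fJe^{-tD}dV=f(0)Y(t)+O(\eta_t)\|f\|_r.
\]
Next multiply \eqref{piola} by $\chi\xi_j$, sum over $j$ and integrate by parts. This gives $Y'=-nY/t+O(\eta_t)$. Since $t^nY(t)\to1$ as $t\to\infty$, it follows that $t^nY(t)=1+O(\eta_t)$. By \eqref{exact} and one more integration by parts,
\[
\int\chi f\beta_t\Omega e^{-tD}dV=t^{-n}f(0)+O(\eta_t)\|f\|_r.
\]
The two assertions follow on replacing $f$ by $\alpha_t$ and by $f\alpha_t$.
\end{proof}

\section{Local to global}\label{global}

Fix $x\in M$ and an adapted chart. We choose the data $(D,\Omega)$, a local potential $\vp$ of $\omega$, the radius $\rho$ and an error size $\eps$ as follows.

\emph{Analytic case.} Let $\Phi(z,\bar z)$ be a local potential of $\omega$. Take
\[
D=\Phi(z,w)-\Phi(z,0)-\Phi(0,w)+\Phi(0,0),\qquad \vp=D(z,\bar z),
\]
and define $\Omega$ by $d\mu=\Omega\,dV$. Take $\rho=\rho_0$ and $\eps=e^{-cs}$ with $c$ small.

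\emph{Smooth case.} Fix $N$. After subtracting a pluriharmonic polynomial, we may assume that the Taylor polynomial $D$ of $\vp$ of degree $4N+7$ has no purely holomorphic or antiholomorphic terms. Let $\Omega$ be the Taylor polynomial of $d\mu/dV$ of the same degree. Take $\rho=s^{-1/4}$ and $\eps=s^{-N-1}$.

In both cases \eqref{data} holds with $\Lambda$ independent of $x$, we have $\eta_s=O(\eps)$, and on $\Ball(3\rho)$
\begin{equation}\label{compare}
\vp\ge\tfrac12|z|^2,\qquad e^{-s\vp}d\mu=(1+O(\eps))\,e^{-sD}\Omega\,dV.
\end{equation}
In the smooth case all constants below are uniform when $\omega$ varies in a $C^\infty$-bounded set of uniformly positive forms.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in\PSH(M,\omega)$ with $u(x)=0$. Apply Proposition \ref{extremal} to $\Psi=s(u+\vp)$. Together with \eqref{compare} it gives
\begin{equation}\label{upper}
\int_Me^{su}d\mu\ge\int_{\Ball(3\rho)}e^{su}d\mu\ge(1-C\eps)Z_s.
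\end{equation}

For the opposite bound, put $u_0=s^{-1}\log|\alpha_s|^2-\vp$, so that $\omega+dd^cu_0=0$. Near $|z|=\rho$ we have $u_0<-\rho^2/3$. Hence
\begin{equation}\label{trial}
u_x=\begin{cases}\max(u_0,-\rho^2/8)&\text{on }\Ball(\rho),\\ -\rho^2/8&\text{elsewhere}\end{cases}
\end{equation}
belongs to $\PSH(M,\omega)$, and $u_x(x)=0$. We have $0\le e^{su_x}-\mathbf 1_{\Ball(\rho)}e^{su_0}\le e^{-s\rho^2/8}$. By \eqref{compare} it follows that
\begin{equation}\label{trialTV}
\|Z_s^{-1}e^{su_x}\mu-\nu_s\|\le C\eps.
\end{equation}
Combining \eqref{upper}, \eqref{trialTV} and Lemma \ref{reproducing}, we obtain
\begin{equation}\label{BZ}
\cB_s(x)=(1+O(\eps))Z_s^{-1}=\sum_{j<\lfloor c_0s\rfloor}a_js^{n-j}+O(s^n\eps).
\end{equation}
This is \eqref{analytic} in the analytic case. In the smooth case the terms with $j>N$ sum to $O(s^{n-N-1})$, because $|a_j|\le C(C_0j)^j$. This gives \eqref{expansion}. The coefficients are identified in \S\ref{coefficients}.
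\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
Put $s=kp/2$. Since $|\sigma|^p=e^{su}$ with $u=k^{-1}\log|\sigma|^2\in\PSH(M,\omega)$, we have $\cB_{k,p}\le\cB_s$.

For the lower bound, choose a holomorphic frame $e_L$ with $|e_L|^2=e^{-\vp}$. As $\alpha_s$ has no zeros, we can set $\sigma_0=\alpha_s^{2/p}e_L^{\otimes k}$. Then $|\sigma_0|^2=e^{ku_0}$ and $|\sigma_0|^p=e^{su_0}$. On the support of $d\chi$ we have $u_0\le-\rho^2/10$.

Since $k\ge2s/p_0$ is large, H\"ormander's estimate gives a solution of $\dbar\tau=\sigma_0\dbar\chi$ with $\|\tau\|_{L^2}\le C\|\dbar\tau\|_{L^2}$. The Bochner--Martinelli formula on balls of radius $k^{-1/2}$ then gives
\[
\sup|\tau|^2\le Ck^n\big(\|\tau\|_{L^2}^2+\sup|\dbar\tau|^2\big)\le Ck^n\rho^{-2}e^{-k\rho^2/10}\le e^{-k\rho^2/20}.
\]
In the last step we used $k\rho^2\ge ck^{1/2}$. Thus $\sup|\tau|^p$ and $\sup|\tau|$ are both $O(\eta_s)$, with constants depending on $p_0$.

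The section $\sigma=\chi\sigma_0-\tau$ is holomorphic. The difference $\big||\sigma|^p-|\chi\sigma_0|^p\big|$ is at most $|\tau|^p$ if $p\le1$, and at most $C|\tau|$ if $1\le p\le p_0$. Hence $|\sigma(x)|^p\ge1-\eta_s$ and $\int_M|\sigma|^pd\mu\le(1+C\eps)Z_s$. We conclude by \eqref{BZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Suppose that $u\in\PSH(M,\omega)$ attains $\cB_s(x)$ up to a factor $1-O(\eps)$, and normalize it for the moment by $u(x)=0$. By \eqref{BZ}, $\int_Me^{su}d\mu=(1+O(\eps))Z_s$. Proposition \ref{extremal}, \eqref{compare} and \eqref{upper} show that the probability measure proportional to $e^{su}\mu$ is within $C\sqrt\eps$ of $\nu_s$. Here $\eps$ can be any negative power of $s$.

It remains to expand the density of $\nu_s$ in the variable $v=\sqrt s\,z$. Apply Taylor's formula in $s^{-1/2}$ to $Q_se^{-sD}$ and to $s^nZ_s$. This gives polynomials $c_j$, with a remainder bounded by $Cs^{-(N+1)/2}(1+|v|)^Ce^{-|v|^2/2}$ on $|v|\le s^{1/4}$. The cutoff contributes $O(s^{-\infty})$.

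In the polarized case, Theorem \ref{Lp} with $p=2$ shows that the same argument applies to $u=k^{-1}\log|K_k(\cdot,x)|^2$. So the polynomials agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
If $[\theta]$ is not pseudoeffective, everything vanishes. Otherwise we use two known facts.
\begin{enumerate}
\item $\theta\ge0$ on $\cC$, and $\vol([\theta])=\int_{\cC}\theta^n$ \cite{BD,DT1}.
\item If $[\theta]$ is big, then $V$ is locally bounded, with locally bounded Laplacian, on a nonempty Zariski open set \cite{DT2}.
\end{enumerate}

Suppose that $\theta(x)>0$ and that $V\ge-|z|^2/8$ near $x$ in a chart adapted to $\theta$. The argument for \eqref{upper} is local, so it applies to $\theta$. The gluing \eqref{trial} works with $V-\rho^2/8$ in place of $-\rho^2/8$, and \eqref{trialTV} persists because $V\le0$. Hence the full expansion holds at $x$. This covers the interior of $\cC\cap\{\theta>0\}$, locally uniformly.

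If $[\theta]$ is not big, then $\cC\cap\{\theta>0\}$ is a null set by (1). If it is big, then by (2) $V$ is locally in $W^{2,p}$, for all $p<\infty$, on an open set of full measure. So $V$ has a second order Taylor expansion almost everywhere. At a density point of $\cC$ this Taylor polynomial vanishes, and the preceding paragraph applies. Thus the expansion holds almost everywhere on $\cC\cap\{\theta>0\}$, and its leading coefficient satisfies $a_0\mu=\theta^n/n!$.

At an arbitrary point $x$, choose a potential of $\theta$ of the form $H(z)+O(|z|^3)$, with $H$ a Hermitian form. The weight $e^{-sH}$ is invariant under $z\mapsto e^{i\vartheta}z$. So the sub-mean value inequality on circles, integrated over $\Ball(R/\sqrt s)$, gives
\[
s^{-n}\cB_s(\theta,\mu)(x)\le C\Big(\int_{\Ball(R)}e^{-H}dV\Big)^{-1}\qquad\text{for }s\ge s(R).
\]
Letting $R\to\infty$ shows that the left side tends to $0$ wherever $\theta$ is not positive definite. Taking $R=1$ shows that $e^{su}\le Cs^n$ on $M$ whenever $\int_Me^{su}d\mu=1$. By the definition of $V$, this implies $\cB_s(\theta,\mu)\le Cs^ne^{sV}$. Hence $s^{-n}\cB_s(\theta,\mu)$ is bounded, and it tends to $0$ off $\cC$. Dominated convergence and (1) complete the proof.
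\end{proof}

\section{Proof of Proposition \ref{jensen}}\label{proofjensen}

The link between sub-mean value inequalities and $dd^c$ of positive currents is classical; see for example \cite{DS}. Our task is to construct such a current for $\nu_t-\nu_{t+1}$.

By convolution we may assume that $\psi$ is smooth near $\overline{\Ball(\rho)}$. Then $\int\psi\,d\nu_t\to\psi(0)$ as $t\to\infty$. It therefore suffices to prove
\begin{equation}\label{monotone}
\int\psi\,d\nu_t-\int\psi\,d\nu_{t+1}\ge-\eta_t\|\psi\|_{L^2(\Ball(\rho))},\qquad t\ge s,
\end{equation}
and to sum over $t=s,s+1,\dots$. We have
\[
d\nu_t-d\nu_{t+1}=Z_t^{-1}\chi\,q\,e^{-tD}dV,\qquad q=Q_t-\frac{Z_t}{Z_{t+1}}Q_{t+1}e^{-D}.
\]
Lemma \ref{reproducing} gives $Z_t/Z_{t+1}=1+O(1/t)$. So by \eqref{Qlimit},
\begin{equation}\label{qlimit}
\|q-q_\infty\|_{3r/2}\le C/t,\qquad q_\infty=Q_\infty(1-e^{-D}).
\end{equation}

\medskip\noindent\emph{Step 1: solving the $dd^c$-equation up to a pluriharmonic term.}
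Define a linear operator $R$ by
\[
t^{-2}\sum_{i,j}\del_{z_i}\del_{w_j}\big(A_{ij}(f)e^{-tD}\big)=(f-\Pi f-Rf)\,e^{-tD}.
\]
By the second identity in \eqref{div}, writing $A_{ij}=A_{ij}(f)$,
\[
Rf=\frac1t\sum_{i,j}\big(A_{ij}D_{z_iw_j}+D_{w_j}\del_{z_i}A_{ij}+D_{z_i}\del_{w_j}A_{ij}\big)-\frac1{t^2}\sum_{i,j}\del_{z_i}\del_{w_j}A_{ij}.
\]
Hence there is $C_1\ge1$ such that
\[
\|Rf\|_{\tau-\delta}\le\frac{C_1}{t\delta}\|f\|_\tau\qquad\text{whenever }\delta\ge1/t\text{ and }r\le\tau-\delta<\tau\le2r.
\]
Apply this to $q$ once with $\delta=r/4$, and then $l=\lfloor rt/8C_1\rfloor$ times with $\delta=2C_1/t$. We get $\|R^jq\|_r\le C2^{-j}/t$ for $1\le j\le l+1$.

Put $F=\sum_{j=0}^lR^jq$. Then $q=F-RF+R^{l+1}q$, and therefore
\begin{equation}\label{complexidentity}
qe^{-tD}=t^{-2}\sum_{i,j}\del_{z_i}\del_{w_j}\big(A_{ij}(F)e^{-tD}\big)+\big(\Pi F+R^{l+1}q\big)e^{-tD}.
\end{equation}
By \eqref{qlimit} we also have $\|F-q_\infty\|_r\le C/t$.

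Now set $w=\bar z$ and take real parts in \eqref{complexidentity}, noting that $q$ and $D$ are real there. Let $H$ be the Hermitian part of the matrix $A(F)$, and let $g=\Real\Pi F$. We obtain
\begin{equation}\label{realidentity}
qe^{-tD}=t^{-2}\sum_{i,j}\del_i\dbar_j\big(H_{ij}e^{-tD}\big)+g\,e^{-tD}+O(e^{-ct})\qquad\text{on }\Ball(\rho).
\end{equation}
Here $g$ is the real part of a holomorphic function which is bounded by $C$ on the polydisc of radius $r$.

\medskip\noindent\emph{Step 2: positivity.}
We have $q_\infty=\Omega(0)\,z\cdot w+O(|(z,w)|^3)$. By Lemma \ref{division}, $A(q_\infty)(0)$ is $\Omega(0)$ times the identity. Since $\|A(F)-A(q_\infty)\|_r\le C/t$,
\[
H_{ij}(z)=\Omega(0)\delta_{ij}+O(|z|+1/t).
\]
We choose $\rho_0$ so small that $H$ is positive definite on $\Ball(\rho_0)$ for all large $t$. This choice depends only on $n$ and $\Lambda$.

\medskip\noindent\emph{Step 3: the pluriharmonic term is negligible.}
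Multiply \eqref{realidentity} by $\chi g$ and integrate. The left side becomes $Z_t\int g\,d(\nu_t-\nu_{t+1})$, which is $O(\eta_t)$ by Lemma \ref{reproducing}. In the first term on the right we integrate by parts twice. Since $\del\dbar g=0$, only terms containing derivatives of $\chi$ remain, and these are $O(\eta_t)$. Thus $\int\chi g^2e^{-tD}dV=O(\eta_t)$. As $\chi e^{-tD}\le1$, we get
\begin{equation}\label{gsmall}
\|\chi g\,e^{-tD}\|_{L^2}\le\eta_t.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Multiply \eqref{realidentity} by $\chi$ and move $\chi$ inside the derivatives. By \eqref{gsmall},
\[
\chi qe^{-tD}=t^{-2}\sum_{i,j}\del_i\dbar_j\big(\chi H_{ij}e^{-tD}\big)+e_t',\qquad\|e_t'\|_{L^2}\le\eta_t,
\]
with $e_t'$ supported in $\Ball(\rho)$. The integral of the first term against $\psi$ is
\[
t^{-2}\int\chi\,e^{-tD}\sum_{i,j}H_{ij}\,\del_i\dbar_j\psi\,dV .
\]
It is nonnegative, because $H$ and the complex Hessian of $\psi$ are both positive semidefinite. Since $Z_t^{-1}=O(t^n)$, this proves \eqref{monotone}. \qed

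\section{Computation of the coefficients}\label{coefficients}

The operator $E$ consists of one division and one differentiation. Hence \eqref{coeff} expresses $a_j$ as a universal polynomial in $1/\Omega(0)$, the Taylor coefficients of $D$ of order at most $2j+2$, and those of $\Omega$ of order at most $2j$. In particular the truncation made in \S\ref{global} does not affect $a_0,\dots,a_N$.

Every germ of a pair $(\omega,\mu)$ occurs on a polarized manifold. Indeed, if $\vp=|z|^2+O(|z|^3)$, add $\chi_0(z/\delta)\big(\vp-\log(1+|z|^2)\big)$ to the Fubini--Study weight on $\mathcal O(1)\to\bC\mathbb P^n$. The curvature stays positive for small $\delta$. On this manifold, Theorem \ref{Lp} with $p=2$ says that the $a_j$ are the coefficients of \eqref{classical}. So they are the classical coefficients, and they do not depend on the chart. This completes the proof of Theorem \ref{main}.

As an illustration, let $\mu=\omega^n/n!$ and use Bochner coordinates, in which
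\[
D=z\cdot w-\tfrac14R_{i\bar jk\bar l}\,z_iz_kw_jw_l+O(|(z,w)|^5).
\]
Up to terms of order three,
\[
\Omega=1-\Ric_{k\bar l}z_kw_l,\qquad J=1-\tfrac12\Ric_{k\bar l}z_kw_l,\qquad PJ=1.
\]
Hence $X_k(J)=\frac12\Ric_{k\bar l}w_l$ to first order. It follows that $a_0=1$ and $a_1=(EJ)(0)=\frac12\Scal$, where $\Scal=\sum_k\Ric_{k\bar k}$.

\begin{proof}[Proof of Corollary \ref{RR}]
Alexakis and Hirachi \cite[\S1.2]{AH} proved that, for $\mu=\omega^n/n!$, the local invariant $a_j$ is the contraction of the $j$th Todd form plus the divergence of a local invariant. Thus on every compact K\"ahler manifold
\[
\int_Ma_j\,\frac{\omega^n}{n!}=\int_M\Td_j(M)\wedge\frac{\omega^{n-j}}{(n-j)!}\qquad(j\le n),
\]
and the left side vanishes for $j>n$. Now integrate \eqref{expansion} and \eqref{analytic}.
\end{proof}

\section{Balanced metrics}

We now prove Theorem \ref{balanced}. We begin with three properties of $\cT_s$, for fixed $s$. In \eqref{T} we may restrict $u$ to the $L^1$-compact set $\{\sup u=0\}$.
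\begin{enumerate}
\item[(a)] $\cT_s$ preserves order and commutes with adding constants. So it is $1$-Lipschitz in the uniform norm.
\item[(b)] On uniformly bounded sets, $\|\cT_s\phi-\cT_s\phi'\|_\infty\le C\|\phi-\phi'\|_{L^1}$. Indeed $e^{su}\le1$, and the integrals in \eqref{T} are bounded below.
\item[(c)] $\cT_s\phi$ is continuous, hence $\omega$-psh. It is upper semicontinuous by compactness and Hartogs' lemma. It is lower semicontinuous because every $\omega$-psh function is a decreasing limit of smooth ones \cite{BK}, so that the supremum may be taken over smooth $u$.
\end{enumerate}

Let $f_0$ be the solution of $(\omega+dd^cf_0)^n/n!=\mu$ with $\mu$-mean zero, given by Yau's theorem \cite{Ya}. The coefficient $a_0$ of $\omega+dd^c\phi$ is $(\omega+dd^c\phi)^n/(n!\mu)$. Its linearization at $f_0$ is the Laplacian, which is onto modulo constants. So we can choose $f_1,f_2,\dots$ of mean zero, one after another, with the following property. If $\phi^N=\sum_{j\le N}f_js^{-j}$ and $\omega_N=\omega+dd^c\phi^N$, then
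\[
\cB_s(\omega_N,\mu)=b_s(1+O(\eps)),\qquad\eps=s^{-N-1},
\]
for constants $b_s$. Here we used the uniformity in $\omega$ noted in \S\ref{global}. Fix $N>n+1$ and put
\[
Sv=\cT_s(\phi^N+v)-\phi^N-s^{-1}\log b_s,\qquad\text{so that}\quad\|S0\|_\infty\le C\eps/s.
\]

\begin{lemma}[Oscillation estimate]\label{oscillation}
If $v$ is continuous and $\omega_N$-psh, and $Sv\le v+\|S0\|_\infty$, then
\[
\osc v\le C(s^{n+2}\eps)^{1/(n+1)}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{balanced}]
For $0<\tau<1$, property (a) and the contraction principle give $v_\tau\in C(M)$ with $v_\tau=(1-\tau)Sv_\tau$. This function is $\omega_N$-psh by (c). From $\|v_\tau\|_\infty\le(1-\tau)(\|v_\tau\|_\infty+\|S0\|_\infty)$ we get
\[
Sv_\tau-v_\tau=\tfrac{\tau}{1-\tau}\,v_\tau,\qquad\|Sv_\tau-v_\tau\|_\infty\le\|S0\|_\infty.
\]
By Lemma \ref{oscillation}, the functions $\tilde v_\tau=v_\tau-\min v_\tau$ are uniformly bounded. Along a sequence $\tau\to0$ they converge in $L^1$, while $S\tilde v_\tau-\tilde v_\tau$ converges uniformly to a constant. By (b), $S\tilde v_\tau$ converges uniformly, and hence so does $\tilde v_\tau$. Adding $\phi^N$ to the limit gives a balanced function.

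Conversely, let $\phi_s$ be balanced and put $v=\phi_s-\phi^N$. Then $Sv=v+\lambda$ for a constant $\lambda$, and $v$ is $\omega_N$-psh by (c). By (a), for every $m$,
\[
\|v+m\lambda\|_\infty=\|S^mv\|_\infty\le\|v\|_\infty+m\|S0\|_\infty.
\]
So $|\lambda|\le\|S0\|_\infty$ and Lemma \ref{oscillation} applies. Since $v$ has mean zero and $N$ is arbitrary, the expansion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{oscillation}]
Assume $\min v=0$ and put $g=1-e^{-sv}$. Let $\nu_x$ be the measure $\nu_s$ constructed for $\omega_N$ at the point $x$. Use the function \eqref{trial} as a competitor for $Sv(x)$. By \eqref{trialTV} and \eqref{BZ},
\[
e^{-sSv(x)}\le\int e^{-sv}d\nu_x+C\eps.
\]
The hypothesis therefore gives
\begin{equation}\label{super}
g(x)\ge\int g\,d\nu_x-C_2\eps\qquad\text{for all }x\in M.
\end{equation}

In the adapted chart at $x$, the density of $\nu_x$ is at most $Cs^ne^{-s|z|^2/2}$. The moments of $z_i$ and $z_iz_j$ are $O(s^{-\infty})$ by Lemma \ref{reproducing}, and the moment of $z_i\bar z_j$ is $s^{-1}\delta_{ij}+O(s^{-3/2})$. Let $\Delta$ be the complex Laplacian of $\omega_N$. Taylor's formula gives
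\begin{equation}\label{generator}
\int W\,d\nu_x=W(x)+s^{-1}\Delta W(x)+O(s^{-3/2}\|W\|_{C^3}),
\end{equation}
where the norm is taken on the ball carrying $\nu_x$.

Fix $y\in M$, with adapted chart $\zeta$, and let $U=\{|\zeta|<Rs^{-1/2}\}$ for a large constant $R$. We claim that there is a smooth function $F$ with
\begin{equation}\label{barrier}
\osc F\le Cs^{n+1},\qquad\int F\,d\nu_x\ge F(x)+s^{-1}\quad\text{for }x\notin U.
\end{equation}
Put $q=|\zeta|^2+s^{-1}$ and $h=\chi_0(\zeta/\delta)\,q^{-n-1}$, with $\delta$ small and fixed. For $Rs^{-1/2}\le|\zeta|\le\delta/2$,
\[
\Delta h=(n+1)q^{-n-3}\big((n+2)|\del q|^2-q\Delta q\big)\ge q^{-n-2}.
\]
At distance $d$ from such a point $x$, the derivatives of $h$ of order at most three are bounded by $Cq(x)^{-n-5/2}(1+sd^2)^{n+3}$. By the Gaussian bound on $\nu_x$, the error in \eqref{generator} for $h$ is therefore $O(s^{-3/2}q^{-n-5/2})=O(R^{-1}s^{-1}q^{-n-2})$. So for $R$ large,
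\[
\int h\,d\nu_x-h(x)\ge\tfrac12s^{-1}q^{-n-2}
\]
at these points. At all other points outside $U$, the left side is at least $-C_3/s$.

For $\delta'<\delta/2$, solve a Poisson equation to find a smooth $W$ with $\Delta W=1$ outside $\{|\zeta|<\delta'\}$ and $\Delta W\ge-C(\delta')^{-2n}$ everywhere. Its $C^3$ norm is bounded in terms of $\delta'$. On $\{|\zeta|<\delta'\}$ we have $q^{-n-2}\ge c(\delta')^{-2n-4}$. Hence $F=h+(C_3+2)W$ satisfies \eqref{barrier} if $\delta'$ is small and fixed and $s$ is large.

By \eqref{super} and \eqref{barrier}, the function $g-2C_2s\eps F$ is strictly larger than its $\nu_x$-average at every $x\notin U$. So it attains its minimum at some $x'\in U$. Comparing with a point where $g=0$, we get $g(x')\le Cs^{n+2}\eps$. The density of $\nu_{x'}$ is at least $cs^n$ on $\{|\zeta|<s^{-1/2}\}$. By \eqref{super}, the average of $g$ over this ball is thus at most $Cs^{n+2}\eps$.

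Finally take $y$ to be a maximum point of $v$, and put $\Theta=sv(y)$. Then $sv\le(1+\Theta)g$ on $M$. Since $v$ is $\omega_N$-psh, averaging over $\{|\zeta|<\kappa s^{-1/2}\}$ with $0<\kappa<1$ gives
\[
\Theta\le C(1+\Theta)\kappa^{-2n}s^{n+2}\eps+C\kappa^2.
\]
Choose $\kappa^{2n+2}=s^{n+2}\eps$, which tends to $0$. Then $\Theta\le C\kappa^2$, and the lemma follows.
\end{proof}

\end{document}
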